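\documentclass{article}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Periodic Categorical Resolutions of Complete Intersections in Positive Characteristic}
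\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective complete intersection, of any dimension and with arbitrary singularities, over an algebraically closed field of characteristic $p$. We show that the $\Z/2$-graded category of perfect complexes on $X$ embeds in a smooth and proper $\Z/2$-graded dg-category. This extends the 2-periodic form of the Kuznetsov--Lunts resolution theorem to complete intersections in positive characteristic, without any appeal to resolution of singularities. The resolving category consists of matrix factorizations of a superpotential with proper critical locus, which we build by extracting approximate $p$th roots at infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

A singular variety can often be resolved by something that is not a variety. The oldest example is due to Auslander \cite{auslander}, who showed that any finite-dimensional algebra, for instance the ring of functions on a fat point, is a corner of an algebra of finite global dimension. Nowadays we say that a \textit{categorical resolution} of a proper scheme $X$ is a fully faithful functor
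$$\Perf(X)\hookrightarrow \mathcal{T}$$
to a smooth and proper dg-category (see \cite{orlovglue}, \cite{efimov2}). Kuznetsov and Lunts \cite{KL} proved that in characteristic zero every proper scheme has one. This is not a formal fact, since Efimov \cite{efimov2} has found a proper dg-algebra with no such embedding.

The proof in \cite{KL} starts from Hironaka's theorem, as does Efimov's construction of smooth compactifications for categories of matrix factorizations \cite{efimov1}. In characteristic $p$ resolution of singularities is available in general only up to dimension three \cite{CP}. Lunts \cite{lunts} showed that $D^b(\mathrm{coh}\,X)$ is smooth over any perfect field, but this category is not proper when $X$ is singular. So we have an obvious question: do smooth and proper resolutions exist in characteristic $p$? As far as we know this has been open even for hypersurfaces, and even if we only ask for a $\Z/2$-graded category, which is the usual setting for Landau--Ginzburg models.

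In this paper we answer the $\Z/2$-graded question for all complete intersections. Let
$$R=k[\beta,\beta^{-1}],\qquad \deg\beta=2,$$
so that an $R$-linear dg-category is the same thing as a $\Z/2$-graded one.

\begin{defn} A \textit{periodic resolution} of $X$ is a fully faithful $R$-linear functor from $\Perf(X)\otimes_k R$ to a dg-category which is smooth and proper over $R$.
\end{defn}

\begin{thm}\label{main} Let $k$ be algebraically closed of characteristic $p>0$. Let $P$ be a smooth projective variety, let $E$ be an ample vector bundle on $P$, and let $X$ be the zero scheme of a regular section $\sigma$ of $E$. Then $X$ has a periodic resolution
$$\Perf(X)\otimes_k R\hookrightarrow \MF(Y',W'),$$
where $Y'$ is a smooth quasi-projective variety and $W'$ is a function on $Y'$ with proper critical locus. The same holds for an arbitrary section $\sigma$ if we take $X$ to be its derived zero locus.
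\end{thm}

There is no condition on $p$, on the dimension, or on the singularities, and $X$ need not be reduced. We should be equally clear about what we do not prove. Our resolutions are not $\Z$-graded, and we do not resolve an arbitrary projective scheme. For such a scheme the theorem only resolves the derived thickening given by a set of homogeneous equations.

The starting point is well known. On the total space $Y=\Tot(E^\vee)$, with tautological section $\lambda$, we have the superpotential
$$W=\langle\lambda,\sigma\rangle .$$
By the global form of Kn\"orrer periodicity \cite{knorrer}, \cite{isik}, \cite{shipman}, perfect complexes on $X$ become matrix factorizations of $W$ supported on the zero section $K\subset Y$. The category $\MF(Y,W)$ fails to be proper because the critical locus of $W$ contains a vector space over each singular point of $X$. However, objects supported on $K$ only see an \'etale neighbourhood of $K$, and we are also free to add a term $uv$ in two new variables. So it is enough to prove the following geometric statement.

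\begin{thm}\label{geom} There is a smooth quasi-projective variety $Y'$ containing a copy of $K$, and a function $W'$ on $Y'$, such that
\begin{enumerate}
\item[(i)] the critical locus of $W'$ is proper, and is contained as a set in $W'^{-1}(0)$;
\item[(ii)] $(Y',W')$ and $(Y\times\A^2,\,W+uv)$ have a common \'etale neighbourhood of $K=K\times\{0\}$.
\end{enumerate}
\end{thm}

Part (ii) means that some quasi-projective variety $T\supset K$ has \'etale maps to both spaces, that the two functions have the same pull-back, and that under each map the preimage of $K$ is $K$, mapping by the identity.

\subsection{An example}\label{sectexample}

We illustrate how a critical locus can be closed up with the simplest case, $W=x^2$ on the plane $\A^2_{x,y}$ (say $p\neq 2$). The critical locus of $x^2+uv$ is the line $x=u=v=0$. It lies in the plane
$$Z=\{u=x,\ v=-x\},$$
on which the superpotential vanishes. Compactify $\A^2_{x,y}$ to $\PP^2$, let $t$ be a local equation for the line at infinity, and over this line use the fibre coordinates
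$$\tilde u=(u-x)/t,\qquad \tilde v=(v+x)/t .$$
This embeds $\A^4$ in the total space of $\cO(-1)^{\oplus2}$ over $\PP^2$, and the closure of $Z$ is the zero section. The superpotential is still regular, because $tx$ is regular and
$$x^2+uv=tx(\tilde v-\tilde u)+t^2\tilde u\tilde v .$$

Our line has now become a $\PP^1$, but we have paid for this with new non-compact components of the critical locus at infinity. Fortunately the zero section can be contracted to a point of an affine variety, so there are plenty of functions that vanish on it to high order. Adding a general one leaves only finitely many critical points off the zero section, and does not change the singularity along the original line.

\subsection{The role of Frobenius}

What made the example work was a factorization $W=ab$, with $a$ and $b$ vanishing on the critical locus. Usually there is no such thing, even if we allow sums of products. For instance $xyz$ does not lie in the square of the ideal $(xy,yz,zx)$ of its critical locus.

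In characteristic $p$ there is a tautological candidate, namely
$$a=W^{1/p},\qquad b=a^{p-1}.$$
Of course these are only functions on an inseparable cover of $Y$, and passing to that cover would destroy the neighbourhood of $K$. The key point is that the coordinates $\tilde u$ and $\tilde v$ only require us to know $a$ locally near infinity, and only up to a small error. Inseparable extensions can be approximated by wildly ramified separable ones, a phenomenon familiar from Artin--Schreier extensions of local fields. In Section \ref{sectroots} we use this idea to find a \textit{smooth} finite cover of a compactification of $Y$ which splits completely over $K$, and on which $W$ is very nearly a $p$th power at infinity. In Section \ref{sectcompact} we run the argument of the example on this cover. The facts that we need about matrix factorizations are in Section \ref{sectMF}.

\subsection{Notation and basics}\label{sectnotation}

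From now on $k$ is algebraically closed of characteristic $p>0$. Critical loci are given their reduced structure. If $D$ is a Cartier divisor we regard sections of $\cO(D)$ as rational functions, and we use the same letter for a function and its pull-backs. The \textit{thick} subcategory generated by some objects is their closure under shifts, cones and direct summands.

An $R$-linear dg-category with a generator is \textit{proper} if its Hom complexes have finite-dimensional $\Z/2$-graded homology, and \textit{smooth} if its diagonal bimodule over $R$ is perfect.

Let $Y$ be a smooth quasi-projective variety with a function $W$. A \textit{factorization} is a $\Z/2$-graded coherent sheaf with an odd endomorphism $d$ such that $d^2=W$. The locally free factorizations form an $R$-linear dg-category, with
\begin{equation}\label{hom}
\Hom(F,F')=\RG\big(Y,\sHom(F,F')\big)
\end{equation}
computed by the \v{C}ech complex of a finite affine cover. We write $\MF(Y,W)$ for its idempotent-complete triangulated hull. We use the following standard facts, which hold in any characteristic \cite{orlovMF}, \cite{EP}, \cite{LS1}. Every factorization has a finite locally free resolution and so defines an object of $\MF(Y,W)$. Short exact sequences give exact triangles. Formula (\ref{hom}) remains true if only $F$ is locally free. In particular a coherent sheaf annihilated by $W$, with $d=0$, is an object of $\MF(Y,W)$.

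\section{Matrix factorizations with supports}\label{sectMF}

The results of this section are essentially known. Lemmas \ref{generation} and \ref{excision} are versions of results of Orlov \cite{orlovformal}. Proposition \ref{smoothproper} follows Dyckerhoff \cite{dyckerhoff}, Lin and Pomerleano \cite{LP}, Preygel \cite{preygel} and Lunts and Schn\"urer \cite{LS2}, and Lemma \ref{koszul} is the easy part of \cite{isik}, \cite{shipman}. Since several of these papers work in characteristic zero we include the proofs.

\subsection{Supports and \'etale neighbourhoods}

\begin{defn} For a reduced closed subscheme $C\subset W^{-1}(0)$, let $\MF_C(Y,W)$ be the thick subcategory generated by the coherent sheaves on $C$.
\end{defn}

\begin{lem}\label{generation} If a locally free factorization $F$ is locally contractible on $Y\setminus C$ then it lies in $\MF_C(Y,W)$.
\end{lem}
\begin{proof}
Pick sections $s_1,...,s_r$ of a line bundle with common zero set $C$, and let $L_n$ be the dual of the Koszul complex on $s_1^n,...,s_r^n$. The colimit of the $L_n$ maps to $\cO_Y$, and the cone is the \v{C}ech complex of the sets $\{s_i\neq0\}$. Since $\sEnd(F)$ is acyclic on these sets, the map
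$$\varinjlim_n\, \Hom(F,L_n\otimes F)\to \Hom(F,F)$$
is a quasi-isomorphism. Hence $F$ is a summand of some $L_n\otimes F$.

The homology sheaves of $L_n$ are supported on $C$, so $L_n\otimes F$ is an iterated extension of shifts of objects $N\otimes F$, with $N$ a coherent sheaf on $C$. On such an object $d^2=0$. It is therefore an extension of $(N\otimes F)/\ker d$ by $\ker d$, and both of these are sheaves on $C$ with zero differential.
\end{proof}

\begin{lem}\label{excision} Let $\phi:T\to Y$ be an \'etale map of smooth quasi-projective varieties such that $\phi^{-1}(C)\to C$ is an isomorphism. Then
$$\phi^*:\MF_C(Y,W)\to \MF_C(T,W)$$
is an equivalence.
\end{lem}
\begin{proof}
Let $N$ and $N'$ be sheaves on $C$, and let $F$ be a locally free model for $N$. Since $\phi$ is flat, $\phi^*F$ is a locally free model for $N$ on $T$. Now $\sHom(F,N')$ and $\sHom(\phi^*F,N')$ are the same complex of sheaves on $C$. So $\phi^*$ is fully faithful on the generators, and it hits all the generators of the target.
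\end{proof}

\subsection{Smoothness and properness}

\begin{prop}\label{smoothproper} Suppose that the critical locus $C$ of $W$ is proper and contained in $W^{-1}(0)$. Then $\MF(Y,W)$ is smooth and proper over $R$.
\end{prop}
\begin{proof}
Differentiating $d^2=W$ in a local trivialization shows that the partial derivatives of $W$ act null-homotopically. So every locally free factorization is locally contractible off $C$, and the homology sheaves of $\sHom(F,F')$ are coherent and supported on $C$. This gives properness. By Lemma \ref{generation} it also shows that $\MF(Y,W)=\MF_C(Y,W)$.

Over a perfect field $D^b(\mathrm{coh}\,C)$ is thickly generated by a single object, and $D^b(\mathrm{coh}\,C\times C)$ is thickly generated by external tensor products \cite[Section 6]{lunts}. The first fact shows that $\MF(Y,W)$ has a generator. Now consider
$$\MF(Y,W)\otimes_R\MF(Y,W)^{op}\to \MF(Y\times Y,\;W\otimes1-1\otimes W),$$
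which sends $(F,F')$ to $F\boxtimes F'^\vee$. It is fully faithful by the K\"unneth formula. The critical locus on the right is $C\times C$, which lies in the zero fibre, so by Lemma \ref{generation} and the second fact the image generates. Hence the functor is a Morita equivalence. The structure sheaf of the diagonal is an object on the right, and
$$\Hom(F\boxtimes F'^\vee,\cO_{\mathrm{diag}})=\RG(Y,F^\vee\otimes F')=\Hom(F,F')$$
naturally in $F$ and $F'$. So the diagonal bimodule is perfect.
\end{proof}

\subsection{Zero loci}

Let $B$ be a smooth quasi-projective variety, and $\sigma$ a section of a vector bundle $E$ on $B$. The structure sheaf of the derived zero locus of $\sigma$ is the Koszul algebra
$$\cK=(\Lambda^\bullet E^\vee,\iota_\sigma),$$
with $E^\vee$ in degree $-1$. If $\sigma$ is regular then $\cK$ is quasi-isomorphic to the structure sheaf of the usual zero scheme. On $q:\Tot(E^\vee)\to B$ we have a factorization
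$$\mathcal{S}=(q^*\Lambda^\bullet E^\vee,\ \iota_\sigma+\lambda\wedge)$$
of $\langle\lambda,\sigma\rangle$. It is locally contractible wherever $\sigma\neq0$ or $\lambda\neq0$.

\begin{lem}\label{koszul} For any vector bundle $H$ on $B$, the endomorphism dga of $q^*H\otimes\mathcal{S}$ is quasi-isomorphic to $\RG(B,\sEnd(H)\otimes\cK)\otimes_kR$.
\end{lem}
\begin{proof}
If we give the fibre coordinates degree 2 then
$$q_*\sEnd(\mathcal{S})=\Lambda^\bullet E\otimes\Sym^\bullet E\otimes\cK$$
becomes a $\Z$-graded sheaf of dgas, and left multiplication is a map of dgas $\cK\to q_*\sEnd(\mathcal{S})$. It is enough to show that this is a quasi-isomorphism.

Define the weight of an element to be the sum of its degrees in $\Lambda^\bullet E$ and $\Sym^\bullet E$. The differential does not decrease the weight. The part that preserves it is the differential of $\cK$ plus the Koszul differential on $\Lambda^\bullet E\otimes\Sym^\bullet E$, so it is acyclic in positive weights. Only finitely many weights occur in each degree, so the projection onto the weight zero part $\cK$ is a quasi-isomorphism. Our map is a section of this projection.
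\end{proof}

\section{Approximate $p$th roots at infinity}\label{sectroots}

We return to the situation of Theorem \ref{main}, so $E$ is ample, $Y=\Tot(E^\vee)$, $K$ is the zero section and $W=\langle\lambda,\sigma\rangle$. We may assume that $E\neq0$. Let $n=\dim Y$, let
$$\bar Y=\Proj\Sym(E\oplus\cO_P)$$
be the usual smooth compactification, and let $D_0$ be the divisor at infinity.

Since $E$ is ample, $\cO(D_0)$ is ample on $D_0$. Sections of its powers extend from $D_0$ to $\bar Y$, so a multiple of $D_0$ is base-point-free. A curve on which $D_0$ has degree zero lies in $Y$. Sections of $\Sym^jE$ for $j>0$ are constant on it, and these define a finite map on $Y\setminus K$ and vanish on $K$, so the curve lies in $K$. Stein factorization now gives a map to a projective variety
$$c:\bar Y\to S$$
which contracts $K$ to a point $o$ and is an isomorphism elsewhere. We fix a multiple $D$ of $D_0$ which is the pull-back of a very ample divisor on $S$. Note that $W$ is a global section of $\cO(D)$.

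The goal of this section is the following.

\begin{prop}\label{cover} For any $m\geq1$ there is a smooth connected projective variety $M$, and a finite surjective map $\pi:M\to\bar Y$, such that
\begin{enumerate}
\item[(i)] $\pi$ is \'etale along $\pi^{-1}(K)$, which is a disjoint union of copies of $K$;
\item[(ii)] if $\Delta=\pi^*D$, then $M$ is covered by open sets $M_\alpha$ with sections $a_\alpha\in\Gamma(M_\alpha,\cO(\Delta))$ satisfying
$$W-a_\alpha^p\in\Gamma\big(M_\alpha,\cO(-pm\Delta)\big).$$
\end{enumerate}
\end{prop}

The difficulty is to keep $M$ smooth. Roughly, $\bar Y$ is the quotient of its Frobenius cover by all vector fields, and we wish to divide only by the vector fields that vanish to high order at infinity. These do not act freely. So we imitate the Godeaux--Serre construction \cite{serre}: we lift the action to a projective bundle where it is free outside a small set, take the quotient, and then cut down by hypersurfaces. The last step is the one used by Kresch and Vistoli \cite{KV} to cover stacks by smooth schemes.

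\subsection{A foliation}

Let $\tilde Y=(\bar Y,\cO^{1/p})$. This is a smooth projective variety with a finite map to $\bar Y$. We write $\tilde Y^\circ$ for the preimage of $Y$, and we continue to write $D$ for the pull-back of $D$. Throughout, $t$ denotes a local equation for $D$ on $\bar Y$. It is a $p$th power on $\tilde Y$, so it is killed by every derivation.

Let $x_1,...,x_s$ be a basis of $H^0(\tilde Y,\cO(D))$. This linear system embeds a neighbourhood of $D$, so
\begin{equation}\label{span}
\mbox{the differentials $d(tx_i)$ span $\Omega_{\tilde Y}$ at every point of $D$.}
\end{equation}
Let $\PP^\ell$ be the projective space with homogeneous coordinates $f_j$ and $w_{ij}$, for $1\leq i\leq s$ and $1\leq j\leq n$. We extend $\tilde Y^\circ\times\PP^\ell$ to a projective bundle
$$\tilde Q\to\tilde Y$$
by using the homogeneous coordinates
$$f_j,\qquad g_{ij}=\frac{w_{ij}-x_if_j}{t^m}$$
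over the domain of $t$. Changing $t$ only multiplies the $g_{ij}$ by a unit, so this makes sense, and $\tilde Q$ is smooth and projective. Let
$$B=\{t=0,\ f_1=...=f_n=0\}\subset\tilde Q .$$
This has codimension $n+1$, and hence dimension $\ell-1$.

Any local vector field $\xi$ on $\tilde Y$ lifts to $\tilde Y^\circ\times\PP^\ell$ by declaring that it kills the $f_j$ and $w_{ij}$. We call these lifts \textit{horizontal}.

\begin{lem} The horizontal vector fields extend to a rank $n$ subbundle $\cF$ of the tangent bundle of $\tilde Q\setminus B$. It is generated by the fields $t^{m+1}\xi$, and it is closed under brackets and $p$th powers.
\end{lem}
\begin{proof}
We have
$$t^{m+1}\xi(f_j)=0,\qquad t^{m+1}\xi(g_{ij})=-\xi(tx_i)f_j ,$$
so $t^{m+1}\xi$ is a regular vector field on $\tilde Q$. This gives a map from the pull-back of $T_{\tilde Y}(-(m+1)D)$ to $T_{\tilde Q}$, which is clearly injective on fibres where $t\neq0$. At a point where $t=0$ and $f_j\neq0$, the field $t^{m+1}\xi$ sends the function $g_{ij}/f_j$ to $-\xi(tx_i)$. So by (\ref{span}) the map is injective on fibres there too, and its image $\cF$ is a subbundle off $B$. A vector field that lies in a subbundle generically lies in it everywhere, so the closure properties follow from those of the horizontal fields.
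\end{proof}

\subsection{The quotient}

Let $Q$ be the topological space $\tilde Q$ with the sheaf of functions that are killed by all horizontal vector fields. Since
$$\cO_{\tilde Q}^p\subset\cO_Q\subset\cO_{\tilde Q},$$
this is a projective variety, finite over the Frobenius twist of $\tilde Q$, and it maps to $\bar Y$. The part of $Q$ over $Y$ is just $Y\times\PP^\ell$. We regard $B$ also as a closed subset of $Q$.

The first claim of the next lemma is the usual smoothness of a quotient by a regular foliation (see \cite{ekedahl}), but we need its proof for the second claim.

\begin{lem}\label{roots} $Q\setminus B$ is smooth. Near any of its points there is a section $a$ of $\cO_Q(D)$ such that $W-a^p$ is a section of $\cO_Q(-pmD)$.
\end{lem}
\begin{proof}
Near a point of $\tilde Q\setminus B$ pick functions $y_1,...,y_n$ whose differentials give a basis of $\cF^\vee$, and let $\partial_1,...,\partial_n$ be the dual basis of $\cF$. The fields $[\partial_i,\partial_j]$ and $\partial_i^p$ lie in $\cF$ and kill all the $y$'s, so they are zero. By Taylor's formula every function $h$ then has a unique expansion
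$$h=\sum_{0\leq \nu_i<p}h_\nu\, y^\nu,\qquad h_\nu\in\cO_Q .$$
So $\tilde Q\to Q$ is faithfully flat near our point. Hence $Q$ is regular there, and so smooth.

The rational function $W^{1/p}$ on $\tilde Y$ has poles bounded by $D$, so $h=tW^{1/p}$ is regular. It is pulled back from $\tilde Y$, so $\cF$ sends it into the ideal $(t^{m+1})$. Since $t\in\cO_Q$, comparing coefficients in $\partial_ih$ shows that $h_\nu\in t^{m+1}\cO_Q$ for all $\nu\neq0$. Put $a=h_0/t$. Then $W^{1/p}-a\in t^m\cO_{\tilde Q}$, and therefore
$$W-a^p\in t^{pm}\cO_{\tilde Q}^p\subset t^{pm}\cO_Q. $$
\end{proof}

\subsection{Cutting down}

A general complete intersection in $Q$ would not split over $K$. To arrange this we contract $K$ before we cut.

\begin{proof}[Proof of Proposition \ref{cover}]
Glue $Q\setminus(K\times\PP^\ell)$ to $c(Y)\times\PP^\ell$ along $(Y\setminus K)\times\PP^\ell$. The result is a variety $Q_S$, proper over $S$, with $Q=Q_S\times_S\bar Y$. All of its fibres are homeomorphic to $\PP^\ell$. The pull-back to $Q$ of $\cO(1)$ from the Frobenius twist of $\tilde Q$ is ample over $\bar Y$, and restricts to $\cO_{\PP^\ell}(p)$ on $Y\times\PP^\ell$. It therefore descends to a relatively ample line bundle on $Q_S$, so $Q_S$ is projective.

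Embed $Q_S$ in a projective space, and intersect it successively with $\ell$ general hypersurfaces of degree $e\geq n$. Call the result $M_S$. It has the following properties.
\begin{enumerate}
\item[(a)] It misses $B$, since $\dim B<\ell$.
\item[(b)] It is smooth of dimension $n$ away from $\{o\}\times\PP^\ell$, by Lemma \ref{roots} and Bertini's theorem for very ample systems.
\item[(c)] The $\ell$ hypersurfaces cut $\{o\}\times\PP^\ell$ transversely in a finite set $\Sigma$, again by Bertini.
\item[(d)] It is finite over $S$. Indeed, containing a given variety of positive dimension imposes at least $e+1>\dim S$ conditions on a hypersurface. So at each step a general hypersurface contains no positive-dimensional component of any fibre.
\end{enumerate}
Let $M=M_S\times_S\bar Y\subset Q$. This is finite over $\bar Y$, and the preimage of $K$ is $K\times\Sigma$. Near $K\times\Sigma$ it is cut out of $Y\times\PP^\ell$ by $\ell$ equations, and by (c) their Jacobian in the $\PP^\ell$ directions is invertible. So $M$ is \'etale over $Y$ there, and with (b) it is smooth of dimension $n$ everywhere. We replace $M$ by one of its connected components, which surjects onto $\bar Y$ for dimension reasons. This gives (i), and we get (ii) by restricting the sections from Lemma \ref{roots}.
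\end{proof}

\section{Compactifying the critical locus}\label{sectcompact}

Fix $M$ as in Proposition \ref{cover}, with $m=2p$. Let $M^\circ=M\setminus\Delta=\pi^{-1}(Y)$, and let $K_1,...,K_r$ be the copies of $K$ in $M^\circ$. We now repeat the two steps of Section \ref{sectexample}. The only change is that the $a_\alpha$ do not quite agree on overlaps, so we get an affine bundle in place of a vector bundle.

\subsection{Extending the superpotential}

Put $b_\alpha=a_\alpha^{p-1}$, which is a section of $\cO((p-1)\Delta)$. We know that
\begin{equation}\label{est1}
W-a_\alpha^p\in\cO(-2p^2\Delta).
\end{equation}
On an overlap $(a_\alpha-a_\gamma)^p$ lies in $\cO(-2p^2\Delta)$, so $a_\alpha-a_\gamma\in\cO(-2p\Delta)$ because $M$ is normal. Factorizing differences of $(p-1)$th powers we deduce
\begin{equation}\label{est2}
a_\alpha-a_\gamma,\ \ b_\alpha-b_\gamma\ \in\cO(-p\Delta),\qquad\quad W^{p-1}-b_\alpha^p\in\cO(-p^2\Delta).
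\end{equation}

We may assume that $\Delta$ has an equation $t$ on each $M_\alpha$. We extend $M^\circ\times\A^2_{u,v}$ to an $\A^2$-bundle
$$\cV\to M$$
by using the fibre coordinates
$$\tilde u=\frac{u-a_\alpha}{t^p},\qquad \tilde v=\frac{v+b_\alpha}{t^p}$$
over $M_\alpha$. By (\ref{est2}) the transition maps are regular and affine-linear. So $\cV$ is smooth, and it is quasi-projective since it is affine over $M$. We also define
$$U=u^p-W,\qquad V=v^p+W^{p-1},\qquad L=\cO(p^2\Delta).$$
The line bundle $L$ is pulled back from an ample line bundle on $S$, and is base-point-free.

\begin{lem}\label{extend} The function $W+uv$ is regular on $\cV$. The functions $U$ and $V$ are sections of the pull-back of $L^{-1}$, and they define a finite bijective morphism
$$\cV\to\Tot(L^{-1}\oplus L^{-1}).$$
\end{lem}
\begin{proof}
Over $M_\alpha$ we have
\begin{align*}
W+uv&=(W-a_\alpha^p)-t^pb_\alpha\tilde u+t^pa_\alpha\tilde v+t^{2p}\tilde u\tilde v,\\
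U/t^{p^2}&=\tilde u^p-(W-a_\alpha^p)/t^{p^2},\\
V/t^{p^2}&=\tilde v^p+(W^{p-1}-b_\alpha^p)/t^{p^2}.
\end{align*}
By (\ref{est1}) and (\ref{est2}) all the coefficients are regular functions on $M_\alpha$.
\end{proof}

Let $Z\subset\cV$ be the preimage of the zero section, with its reduced structure. It is finite and bijective over $M$, so it is projective and connected. Since $W$ vanishes on $K$ we have
$$Z\cap(K_i\times\A^2)=K_i\times\{0\}$$
as sets. Let $\Gamma$ be the ring of global functions on $\cV$, and put
$$\cV^\circ=\cV\setminus\Big(Z\cup\bigcup_iK_i\times\A^2\Big).$$

\begin{lem}\label{contract} $\Gamma$ is finitely generated, and $\cV^\circ\to\Spec\Gamma$ is an open immersion.
\end{lem}
\begin{proof}
Let $h_1=1,h_2,...,h_N$ be a basis of $H^0(M,L)$. These sections embed $\Tot(L^{-1}\oplus L^{-1})$ as a closed subvariety of $M\times\A^{2N}$. So by Lemma \ref{extend} the functions $h_jU$ and $h_jV$ give a proper map $\cV\to\A^{2N}$. Hence $\Gamma$ is finitely generated, and $\cV\to\Spec\Gamma$ is the Stein factorization. By Zariski's Main Theorem \cite[4.4.1]{EGA} it is an open immersion on the set of points that are isolated in their fibres. So we only have to show that no complete curve meets $\cV^\circ$.

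Let $C\subset\cV$ be a complete irreducible curve not contained in $Z$. Then $U$ or $V$ is a non-zero section of $L^{-1}$ on $C$, so $C$ maps to a point of $S$. But $\cV\to\bar Y$ is affine, so the image of $C$ in $\bar Y$ is a curve. This curve is contracted by $c$, so it lies in $K$, and $C$ lies in some $K_i\times\A^2$.
\end{proof}

\subsection{A general perturbation}

Let $\mathfrak{n}\subset\Gamma$ be the linear span of the functions $h_jU$ and $h_jV$. Their common zero set is $Z$. The functions $u$ and $v$ have poles bounded by $p\Delta$, so the six functions
$$U,\ \ uU,\ \ vU,\ \ V,\ \ uV,\ \ vV$$
are regular on $\cV$. Choose a finite-dimensional subspace $\Gamma_0\subset\Gamma$ which contains these, contains $1$, and generates $\Gamma$. Our space of perturbations is the finite-dimensional vector space
$$\mathcal{G}=\mathfrak{n}\cdot\mathfrak{n}\cdot\Gamma_0\subset\Gamma .$$

\begin{lem}\label{perturb} For general $G\in\mathcal{G}$, the critical points of $W+uv+G$ outside $Z$ are contained in a closed subset of $\cV$ that is disjoint from $Z$.
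\end{lem}
\begin{proof}
Let $y\in\cV^\circ$. By Lemma \ref{contract} the map $\Gamma_0\to\cO_y/\mathfrak{m}_y^2$ is surjective, and some element of $\mathfrak{n}$ is a unit at $y$. So $\mathcal{G}\to\cO_y/\mathfrak{m}_y^2$ is also surjective. This means that
$$\{(y,G)\ :\ d(W+uv+G)_y=0\}\subset\cV^\circ\times\mathcal{G}$$
is a bundle of affine spaces over $\cV^\circ$, of total dimension $\dim\mathcal{G}$. Hence for general $G$ there are only finitely many critical points in $\cV^\circ$.

Now restrict to $K_i\times\A^2$. Any function here depends only on $(u,v)$, and we have $W=0$, $U=u^p$ and $V=v^p$. The space $\mathcal{G}$ contains $U^3$, $uU^3$, $vU^3$ and the corresponding three functions for $V$, so it surjects onto 1-jets at each point of $\A^2\setminus\{0\}$. By the same dimension count, for general $G$ the restricted function has a finite set $\Sigma_i$ of critical points in $\A^2\setminus\{0\}$.

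So all the critical points outside $Z$ lie in the union of a finite subset of $\cV^\circ$ with the sets $K_i\times\Sigma_i$. This union is proper, hence closed, and it is disjoint from $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Fix a general $G$. Let $Y'\subset\cV$ be the complement of the closed set from Lemma \ref{perturb}, and let
$$W'=W+uv+G .$$
We identify $K$ with $K_1\times\{0\}\subset Z$. The critical locus of $W'$ is a closed subset of $Z$, so it is proper. Since $Z$ is projective and connected $W'$ is constant on it, and evaluating on $K$ shows that the constant is zero. This proves (i).

For (ii) we work on $Y'\cap(M^\circ\times\A^2)$. Here the $h_j$ are regular, so
$$G=(u^p-W)\,\theta+(v^p+W^{p-1})\,\theta'$$
for some regular functions $\theta$ and $\theta'$ that vanish on $Z$. Since $p\geq2$ we can collect terms to get
$$W'=(1+g_0)W+uv+g_1u^2+g_2v^2,$$
where $g_0$, $g_1$ and $g_2$ are regular and vanish on $K$. Introduce a new variable $\rho$, and let $T$ be the hypersurface
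$$\rho-g_1\rho^2=g_2 .$$
This contains a copy of $K$ at $\rho=0$, and the projection $\psi:T\to Y'$ is \'etale along it. On $T$ the quadratic part factorizes, and we have
$$W'=(1+g_0)W+(u+\rho v)\big(g_1u+(1-\rho g_1)v\big).$$

Write $(x,\lambda)$ for the composite $T\to M^\circ\to Y$, so $x\in P$ and $\lambda\in E^\vee_x$. Define $\phi:T\to Y\times\A^2$ by
$$\phi=\big(x,\ (1+g_0)\lambda,\ u+\rho v,\ g_1u+(1-\rho g_1)v\big).$$
Since $W$ is linear in $\lambda$ we have $\phi^*(W+uv)=\psi^*W'$. The map $(x,\lambda,u,v)$ is \'etale along $K$, because $\pi$ is. It differs from $\phi$ only by products of two functions that vanish on $K$. So $\phi$ is also \'etale along $K$, and is the identity on it.

Shrink $T$ so that both maps are \'etale. Then $K$ is open and closed in each of $\phi^{-1}(K)$ and $\psi^{-1}(K)$, being a section of a separated \'etale map. We delete the remaining parts of these two closed sets, and (ii) follows.
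\end{proof}

\subsection{The resolution}

It only remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be a vector bundle that generates $\Perf(P)$, for example a sum of enough consecutive powers of a very ample line bundle. The map $X\to P$ is affine, so the restriction of $H$ generates $\Perf(X)$. Hence $\Perf(X)\simeq\Perf(A)$ for the dga
$$A=\RG\big(P,\sEnd(H)\otimes\cK\big),$$
where $\cK$ is the Koszul algebra of $\sigma$.

We apply Lemma \ref{koszul} to the section $(\sigma,u)$ of $E\oplus\cO$ over $P\times\A^1$. The extra variable and the extra equation do not change $A$ up to quasi-isomorphism, and the superpotential is $W+uv$ on $Y\times\A^2$. We get a locally free factorization with endomorphism dga $A\otimes_kR$ which is locally contractible off $K$. By Lemma \ref{generation} it defines a fully faithful $R$-linear functor
$$\Perf(X)\otimes_kR\hookrightarrow\MF_K(Y\times\A^2,\,W+uv).$$
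By Theorem \ref{geom}(ii) and Lemma \ref{excision} we have $R$-linear equivalences
$$\MF_K(Y\times\A^2,\,W+uv)\ \simeq\ \MF_K(T,W')\ \simeq\ \MF_K(Y',W').$$
The last category is a full subcategory of $\MF(Y',W')$, which is smooth and proper by Theorem \ref{geom}(i) and Proposition \ref{smoothproper}.
\end{proof}

In characteristic zero we can tensor the resolutions of \cite{KL} with $R$, so we have:

\begin{cor} Over any algebraically closed field, every complete intersection in projective space has a periodic resolution.
\end{cor}

\begin{rem} The $\Z$-grading on $\Perf(X)$ corresponds to the $\mathbb{G}_m$-action that rescales $\lambda$. Neither the cover $M$ nor the perturbation $G$ respects this action, and this is why we only get a $\Z/2$-graded category. The other restriction in Theorem \ref{main} enters in two places. We need $X$ to be a zero locus in order to have a superpotential on a smooth space at all, and we need $E$ to be ample in order to contract $K$.
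\end{rem}

\end{document}
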